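\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Isom}{Isom}
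\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disp}{disp}

\title[Superrigidity for arbitrary CAT(0) targets]{Superrigidity of higher rank lattices\\ for arbitrary CAT(0) targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in the isometry group of an irreducible symmetric space $X$ of noncompact type and rank at least two. We prove that every equivariant harmonic map from $X$ to a complete CAT(0) space is constant or, after scaling, an isometric embedding. Nothing is assumed about regularity, dimension, local compactness or extendability of geodesics in the target. We deduce a superrigidity theorem for all isometric actions of $\Gamma$ on complete CAT(0) spaces. In particular, $\Gamma$ has a fixed point on every complete CAT(0) space of dimension less than $\dim X$, which is sharp, and on every piecewise Euclidean or piecewise hyperbolic CAT(0) complex with finitely many shapes, of any dimension.
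\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is an irreducible symmetric space of noncompact type and rank at least $2$, and $n=\dim X$. All CAT(0) spaces are complete and nonempty, and all actions on them are isometric. A map $f\colon X\to Y$ is a \emph{homothety} if $d(f(x),f(x'))=\lambda\, d(x,x')$ for some constant $\lambda\ge0$. Thus a homothety into a CAT(0) space is either constant or has as image a closed convex rescaled copy of $X$. An equivariant map is \emph{harmonic} if it has finite energy in the sense of Korevaar and Schoen \cite{KS} and minimizes energy among equivariant maps.

Daskalopoulos and Mese \cite{DM1} studied the uniqueness of equivariant harmonic maps into symmetric spaces and Euclidean buildings. The main use of such maps is in rigidity theory, where one wants to show that they are totally geodesic. For domains $X$ as above this has been proved for one class of targets at a time. We prove it for all CAT(0) targets.

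\subsection{Results}
Let $\Gamma<\Isom(X)$ be a lattice, uniform or not.

\begin{mainthm}\label{A}
Let $\Gamma$ act on a CAT(0) space $Y$. Every equivariant harmonic map $X\to Y$ is a homothety.
\end{mainthm}

Fix a finite generating set of $\Gamma$, and let $\disp(y)$ be the maximum of $d(y,\gamma y)$ over the generators. Following Monod \cite{Mo}, call the action \emph{non-evanescent} if the sublevel sets of $\disp$ are bounded. For proper $Y$ this means exactly that $\Gamma$ fixes no point at infinity.

\begin{mainthm}\label{B}
Let $\Gamma$ act on a CAT(0) space $Y$.
\begin{enumerate}
\item There are points $y_j\in Y$ with $\disp(y_j)$ bounded, and an equivariant homothety from $X$ to the ultralimit $Y_\omega=\lim_\omega(Y,y_j)$.
\item If the action is non-evanescent, there is an equivariant homothety $X\to Y$. So either $\Gamma$ fixes a point of $Y$, or it preserves a closed convex rescaled copy of $X$, on which the action extends to $\Isom(X)$.
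\end{enumerate}
\end{mainthm}

Some hypothesis is needed in (2), as the action on the negatively curved warped product $\R\times_{e^t}X$ shows. In the next statement, dimension is Kleiner's geometric dimension, the supremum of the topological dimensions of compact subsets \cite{Kl}.

\begin{maincor}\label{C}
An action of $\Gamma$ on a CAT(0) space $Y$ has a fixed point in $Y$ in each of the following cases.
\begin{enumerate}
\item $\dim Y<\dim X$.
\item $Y$ is a piecewise Euclidean or piecewise hyperbolic complex with finitely many isometry types of cells, and the action is cellular.
\end{enumerate}
\end{maincor}

The action on $X$ shows that the bound in (1) is sharp.

\begin{maincor}\label{D}
Let $Y$ be a proper CAT(0) space.
\begin{enumerate}
\item If $\Gamma$ acts properly and cocompactly on $Y$, then $Y$ lies within bounded distance of an invariant convex rescaled copy of $X$.
\item If $\Isom(X)^0$ acts continuously on $Y$ with no fixed point at infinity, then there is an equivariant homothety $X\to Y$.
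\end{enumerate}
\end{maincor}

Both parts fail for real hyperbolic spaces, by the exotic deformations of Monod and Py \cite{MP}.

\subsection{Previous results}
Margulis \cite{Ma} proved superrigidity for linear representations over local fields. Corlette \cite{Co} and Gromov and Schoen \cite{GS} introduced the harmonic map approach. Mok, Siu and Yeung \cite{MSY} and Jost and Yau \cite{JY} treated uniform higher rank lattices and Riemannian targets. The method was then extended to complexes with a branching differentiable structure \cite{DMV}, to infinite-dimensional manifolds of finite telescopic dimension \cite{Du}, to the Weil--Petersson completion of Teichm\"uller space \cite{DM2}, and to Euclidean buildings that need not be locally finite \cite{BDM}. Each extension needs a regularity theorem, specific to the target, in order to apply a Bochner formula.

For general CAT(0) targets, superrigidity was known for irreducible lattices in \emph{products}, by Monod \cite{Mo} and by Gelander, Karlsson and Margulis \cite{GKM}. Their arguments use the commuting factors. Caprace and Monod \cite{CM} treated certain non-uniform lattices such as $\mathrm{SL}_m(\Z)$, under hypotheses on the target or on the action.

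Farb \cite{Fa} conjectured a fixed point theorem for CAT(0) complexes of dimension less than the \emph{rank}, and proved it for some non-uniform lattices. The conjecture was recently proved by S.~Bader, Sh.~Bader, U.~Bader and Sauer \cite{BBBS}, who obtain finite orbits even on contractible complexes of such dimensions. For the CAT(0) complexes of Corollary~\ref{C}(2) we remove the dimension bound. Corollary~\ref{D}(1) was known for geodesically complete $Y$, by Leeb \cite{Le}.

To my knowledge, Theorems~\ref{A} and~\ref{B} are new for every $X$, already for uniform lattices in $\mathrm{SL}_3(\R)$. We do not treat lattices in $p$-adic groups or in groups of rank one.

\subsection{Method}
We use no Bochner formula and no regularity theory beyond Lipschitz continuity. After inducing, $G=\Isom(X)$ acts on a CAT(0) space $Z$. There are three steps.

First (Section~\ref{s:angle}), for suitable pairs of directions at a point of $X$, the fixed sets in $Z$ of their stabilizers meet at an angle no smaller than the angle between the directions. This is a sharp nonlinear spectral gap. For $\mathrm{SL}_3(\R)$ it extends to all CAT(0) targets the fact that the Funk transform has norm $1/2$ on functions of mean zero. Linear spectral gaps do not transfer to CAT(0) targets in general \cite{Ko}.

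Second (Section~\ref{s:equality}), we reduce the equality case to Hilbert space. We move the base point of the visual measure in small steps and split off one real coordinate at each step. This is inspired by Eldan's stochastic localization \cite{El}, with Hopf's barrier argument in place of Brownian motion.

Third (Section~\ref{s:triangle}), we apply these results at the vertices of a minimal triangle of fixed points. Its angles sum to at least $\pi$, so equality holds, and the equality case produces geodesic lines. The angle count is in the spirit of Garland's method \cite{Ga} and its later forms \cite{DJ,Wa,IN}.

\section{Preliminaries}\label{s:prelim}

We use \cite{BH} for CAT(0) geometry. Let $Y$ be a CAT(0) space.

\subsection*{Projections and barycenters}
The projection $P$ onto a closed convex set $C\subset Y$ is $1$-Lipschitz, and
\begin{equation}\label{proj}
d^2(y,c)\ge d^2(y,Py)+d^2(Py,c)\qquad(c\in C).
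\end{equation}
A probability measure $\nu$ with separable support and finite second moment has a barycenter $\bary\nu$, the unique minimizer of $\int d^2(\cdot,y)\,d\nu(y)$. By \cite[Theorem 6.3]{St} and Kantorovich duality,
\begin{equation}\label{W1}
d(\bary\nu,\bary\nu')\le\sup\Bigl\{\int\varphi\,d\nu-\int\varphi\,d\nu' : \varphi\colon Y\to\R\text{ is $1$-Lipschitz}\Bigr\}.
\end{equation}
In particular $d(\bary F_*\mu,\bary F'_*\mu)\le\int d(F,F')\,d\mu$. If a compact group $L$ acts on $Y$ and the orbit map of $y$ is continuous, then the barycenter of the orbit is the projection $P_Ly$ of $y$ onto the fixed set $Y^L$.

Fix a smooth radial probability density on $X$ supported in a ball of radius $r$. For a locally square integrable $f\colon X\to Y$, let $S_rf(p)$ be the barycenter of $f$ with respect to this density centered at $p$. The map $S_rf$ is locally Lipschitz by \eqref{W1}, and it is equivariant if $f$ is.

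\subsection*{Differentials}
A Lipschitz map $F$ from a Riemannian manifold to $Y$ has a metric differential at almost every point \cite{Ki}. This is a seminorm $V\mapsto|dF(V)|$ on the tangent space, and its square is a quadratic form \cite[\S2.3]{KS}.

\subsection*{Cones}
A \emph{cone} $T$ is the Euclidean cone over a complete CAT(1) space, with apex $0$. Put $|v|=d(0,v)$ and
\[
\ip vw=\tfrac12\bigl(|v|^2+|w|^2-d^2(v,w)\bigr)=|v||w|\cos\angle(v,w).
\]
Real Hilbert spaces are cones, and so are the completed tangent cones of CAT(0) and CAT(1) spaces. A probability measure $\nu$ on $T$ is \emph{balanced} if $\int\ip wv\,d\nu(w)\le0$ for all $v\in T$. Equivalently, $\bary\nu=0$. The map $\log_y\colon Y\to T_yY$ is $1$-Lipschitz. By the first variation formula it sends a measure with barycenter $y$ to a balanced measure.

\begin{lemma}\label{split}
Let $\nu$ be a compactly supported probability measure on a cone $T$. There are $e\in T$ with $\int\ip we\,d\nu(w)\ge0$, a cone $T'$, and a map $T\to T'$, $w\mapsto w'$, such that the image of $\nu$ is balanced and
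\[
\ip vw\le\ip ve\ip we+\ip{v'}{w'}\qquad(v,w\in T),
\]
with equality when $v=w$.
\end{lemma}

\begin{proof}
If $\nu$ is balanced, take $e=0$ and $T'=T$. Otherwise let $e$ be the unit vector in the direction of $\bary\nu$. It maximizes $\int\ip we\,d\nu(w)$ on the link $\Sigma$ of $T$. Let $T'$ be the tangent cone of $\Sigma$ at $e$. If $w\neq0$ and $0<\angle(e,w)<\pi$, let $w'$ have length $|w|\sin\angle(e,w)$ and point along the geodesic of $\Sigma$ from $e$ to $w/|w|$. Otherwise put $w'=0$.

For unit vectors $v,w$ at angles $a,b$ from $e$, the required inequality reads
\[
\cos\angle(v,w)\le\cos a\cos b+\sin a\sin b\cos\angle(v',w').
\]
If $a+b+\angle(v,w)<2\pi$, this is CAT(1) angle comparison. If not, the left side is at most $\cos(a+b)$. Finally, let $e_t$ be a unit speed geodesic of $\Sigma$ leaving $e$ in the direction $\zeta$. Then $\frac d{dt}\big|_{0+}\ip w{e_t}=\ip{w'}\zeta$, so maximality gives $\int\ip{w'}\zeta\,d\nu\le0$. Such directions $\zeta$ are dense in the link of $T'$.
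\end{proof}

\subsection*{Ultralimits}
Fix a non-principal ultrafilter $\omega$. Ultralimits of pointed CAT(0) spaces are CAT(0), and ultralimits of cones based at their apexes are cones. Suppose $F_j$ are uniformly Lipschitz and uniformly bounded maps from a compact space. Then the functions $d(F_j(\cdot),y_j)$ converge uniformly along $\omega$ for each bounded sequence $y_j$. Hence barycenters, and the property of being balanced, pass to the ultralimit.

\section{The angle inequality}\label{s:angle}

In this section and the next, $G$ is a Lie group acting isometrically on $X$ with finite kernel and with image containing $\Isom(X)^0$. Let $K$ be the stabilizer of $o\in X$. Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, with involution $\sigma$. We give $\fg$ the inner product, obtained from the Killing form and $\sigma$, that extends the metric on $\fp=T_oX$.

Let $\fa\subset\fp$ be maximal abelian and $\fm$ its centralizer in $\fk$. We view the restricted root system $\Phi$ as a subset of $\fa$ and fix a positive chamber, with Iwasawa decomposition $G=KAN$. For a positive root $\gamma$ put $\fk_\gamma=(1+\sigma)\fg_\gamma$ and $\fp_\gamma=(1-\sigma)\fg_\gamma$.

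\begin{definition}
Let $\xi_1,\xi_2$ be unit vectors in the closed positive chamber, at an angle $\theta\in(0,\pi/2)$, with stabilizers $K_1,K_2$ in $K$. The pair is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] There are $r_i\in K_i$ with $\xi_2+r_1\xi_2=2\cos\theta\,\xi_1$ and $\xi_1+r_2\xi_1=2\cos\theta\,\xi_2$.
\item[(A2)] For at least one ordering $(i,j)$ of $\{1,2\}$, both $K\xi_i$ and $K_j\xi_i$ are connected.
\end{enumerate}
\end{definition}

The definition is symmetric, so every statement below also holds with the indices exchanged. Fix an admissible pair. Choose an orthonormal basis $(\kappa_j)$ of $\fk$ adapted to $\fk=\fm\oplus\bigoplus\fk_\gamma$. For $\kappa_j\in\fk_\gamma$ put $a_j=\gamma(\xi_1)\ge0$ and $b_j=\gamma(\xi_2)\ge0$. For $\kappa_j\in\fm$ put $a_j=b_j=0$. Let $J=\{j:a_jb_j>0\}$.

Let $\fu_i$ be the orthogonal complement in $\fk$ of the Lie algebra $\fk_i$ of $K_i$. Then $\fu_1$ is spanned by the $\kappa_j$ with $a_j>0$, and $\fu_2$ by those with $b_j>0$. Define $D_1$ on $\fu_1$ by $D_1\kappa_j=(b_j/a_j)\kappa_j$, and $D_2$ on $\fu_2$ by $D_2\kappa_j=(a_j/b_j)\kappa_j$. The operator $D_1$ is characterized by the property that $[D_1\kappa,\xi_1]$ is the orthogonal projection of $[\kappa,\xi_2]$ onto $[\fk,\xi_1]$. This description is linear in $\xi_2$ and $K_1$-equivariant. So (A1) gives
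\begin{equation}\label{Did}
D_i+\Ad(r_i)D_i\Ad(r_i)^{-1}=2\cos\theta\cdot\mathrm{id}\quad\text{on }\fu_i .
\end{equation}

Let $Y$ be a CAT(0) space and $\cL=L^2(K,Y)$, which is again CAT(0). Let $\cL_i\subset\cL$ be the closed convex set of right $K_i$-invariant maps. The projection $P_i$ onto $\cL_i$ takes barycenters over the cosets $kK_i$, so it preserves Lipschitz maps. Regard the $\kappa_j$ as left-invariant vector fields. For Lipschitz $F\colon K\to Y$ put
\[
\cE(F)=\sum_j\int_K|dF(\kappa_j)|^2 .
\]

\begin{lemma}\label{energy}
Let $m\in\cL_1$ and $c\in\cL_2$ be Lipschitz. Then
\begin{gather}
\sum_{j\in J}\frac{b_j}{a_j}\int|dm(\kappa_j)|^2=\cos\theta\,\cE(m),\qquad
\sum_{j\in J}\frac{a_j}{b_j}\int|dc(\kappa_j)|^2=\cos\theta\,\cE(c),\label{trace}\\
\cE(P_2m)\le\sum_{j\in J}\int|dm(\kappa_j)|\,|d(P_2m)(\kappa_j)|.\label{firstvar}
\end{gather}
Consequently $\cE(P_2m)\le\cos^2\theta\;\cE(m)$.
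\end{lemma}

\begin{proof}
The quadratic form $q(\kappa)=\int|dm(\kappa)|^2$ vanishes on $\fk_1$ and is $\Ad(K_1)$-invariant. By \eqref{Did}, $\tr(qD_1)=\cos\theta\,\tr q$. This is the first identity in \eqref{trace}, and the second is symmetric.

Since $|dF|^2$ is a quadratic form, its trace can also be computed in a right-invariant frame. Thus
\[
\cE(F)=\sum_j\lim_{t\to0}t^{-2}d_\cL^2\bigl(F(e^{t\kappa_j}\,\cdot),F\bigr).
\]
The map $P_2$ is $1$-Lipschitz and commutes with left translations, so $\cE(P_2F)\le\cE(F)$. Let $F_t$, $0\le t\le1$, be the geodesic from $F_0=P_2m$ to $F_1=m$. Then $P_2F_t=F_0$. By convexity of the distance,
\[
\cE(F_0)\le\cE(F_t)\le\sum_j\int\bigl((1-t)|dF_0(\kappa_j)|+t|dm(\kappa_j)|\bigr)^2 .
\]
Differentiating at $t=0$ gives \eqref{firstvar}, since the products with $j\notin J$ vanish. The last assertion follows from \eqref{firstvar}, Cauchy--Schwarz and \eqref{trace}.
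\end{proof}

The next proposition turns this decay of energy into an estimate for distances.

\begin{proposition}\label{alt}
Let $m_0\in\cL_1$ be Lipschitz, and put $m_1=P_2m_0$, $m_2=P_1m_1$, and so on. Then $m_j$ converges in $\cL$ to a constant map $v$, and
\[
d(m_j,m_{j+1})\ge\sin\theta\;d(m_j,v)\qquad\text{for all }j.
\]
\end{proposition}

\begin{proof}
Choose $i$ with $K\xi_i$ connected. Every $l\in K$ lies in $e^\kappa K_i$ for some $\kappa$ of bounded length. So $\int d^2(F(k),F(kl))\,dk\le C\cE(F)$ for Lipschitz $F\in\cL_i$. Averaging over $l$ shows that $F$ is within $C\cE(F)^{1/2}$ of a constant. By Lemma~\ref{energy}, every second $m_j$ is within $C\cos^j\theta$ of a constant. The same then holds for all $j$, because the projections are $1$-Lipschitz and fix the constants. Hence $\delta_j=d(m_j,m_{j+1})\le C\cos^j\theta$. So $m_j$ converges to a constant $v$, and
\begin{equation}\label{rate}
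R_j=d(m_j,v)\le C'\cos^j\theta .
\end{equation}

It suffices to prove the inequality for $j=0$. Suppose that $R_0>0$ and $\delta_0/R_0<\sin\theta$. Put $s_j=\delta_j/R_j$. If $s_j<1$, then $R_{j+1}\ge R_j-\delta_j>0$. Let $\alpha_j$ be the Euclidean comparison angle at $v$ of the triangle $(v,m_j,m_{j+1})$. By \eqref{proj}, $R_{j+1}\le R_j$ and $\alpha_j\le\pi/2$. The point $m_{j+2}$ is the projection of $m_{j+1}$ onto a convex set containing the segment $[v,m_j]$. So triangle comparison gives $s_{j+1}\le\sin\alpha_j$. The law of cosines now gives
\[
s_j^2=\sin^2\alpha_j+\Bigl(\cos\alpha_j-\frac{R_{j+1}}{R_j}\Bigr)^2\ge s_{j+1}^2+\Bigl(\cos\alpha_j-\frac{R_{j+1}}{R_j}\Bigr)^2 .
\]
By induction all $R_j$ are positive and $s_j$ is nonincreasing. Moreover $\sin\alpha_j\le s_0$ and $\cos\alpha_j-R_{j+1}/R_j\to0$. Thus $\liminf R_{j+1}/R_j\ge(1-s_0^2)^{1/2}>\cos\theta$, which contradicts \eqref{rate}.
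\end{proof}

Taking $m_0(k)=kz$ gives the following.

\begin{corollary}\label{angle}
Let $K$ act on a CAT(0) space $Z$, and let $z\in Z^{K_1}$ have a Lipschitz orbit map. Then $d(z,Z^{K_2})\ge\sin\theta\;d(z,Z^K)$.
\end{corollary}

Now let $Y$ be a cone. Write $\|m\|^2=\int|m|^2$ and $\ip mc=\int\ip{m(k)}{c(k)}\,dk$, and put
\[
Q(m,c)=\tfrac12\cos\theta\,\bigl(\|m\|^2+\|c\|^2\bigr)-\ip mc .
\]

\begin{corollary}\label{gap}
Let $m\in\cL_1$ and $c\in\cL_2$ be Lipschitz maps to a cone, and suppose the distribution of $m$ is balanced. Then $Q(m,c)\ge0$. If $Q(m,c)=0$, then
\begin{equation}\label{eigen}
\|m\|=\|c\|,\qquad P_2m=\cos\theta\;c,\qquad P_1c=\cos\theta\;m,
\end{equation}
and at almost every point of $K$
\begin{equation}\label{speeds}
\frac{|dm(\kappa)|}{\gamma(\xi_1)}=\frac{|dc(\kappa)|}{\gamma(\xi_2)}\qquad\text{whenever }\kappa\in\fk_\gamma\text{ and }\gamma(\xi_1)\gamma(\xi_2)>0 .
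\end{equation}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{alt} with $m_0=m$. Since $m$ is balanced, $d(m,v)\ge\|m\|$, with equality only if $v=0$. So $d(m,tc)\ge\sin\theta\,\|m\|$ for all $t\ge0$. This gives $\ip mc\le\cos\theta\,\|m\|\|c\|$, and hence $Q\ge0$.

If $Q=0$, then $\|m\|=\|c\|$ and $d(m,\cos\theta\,c)=\sin\theta\,\|m\|$. This forces $v=0$ and $m_1=\cos\theta\,c$. Likewise $d(m_1,\cos^2\theta\,m)=\sin\theta\,\|m_1\|$ forces $m_2=\cos^2\theta\,m$. This proves \eqref{eigen}. Lemma~\ref{energy} now gives $\cE(m)=\cE(c)$ and $\sum_J\int|dm(\kappa_j)||dc(\kappa_j)|\ge\cos\theta\,\cE(c)$. By \eqref{trace},
\begin{equation}\label{square}
\sum_{j\in J}\int\Bigl(\sqrt{b_j/a_j}\,|dm(\kappa_j)|-\sqrt{a_j/b_j}\,|dc(\kappa_j)|\Bigr)^2\le0 .
\end{equation}
Letting the adapted basis run over a countable dense set gives \eqref{speeds}.
\end{proof}

\section{The equality case}\label{s:equality}

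\begin{theorem}\label{equality}
Let $K$ act on a cone $T$, fixing the apex. Let $v_i\in T^{K_i}$ be unit vectors with Lipschitz orbit maps. Suppose that the orbit of $v_1$ is balanced and that $\angle(v_1,v_2)\le\theta$. Then
\[
\angle(v_i,wv_i)\ge\angle(\xi_i,w\xi_i)
\]
for $i=1,2$ and for every $w$ in the group generated by $r_1$ and $r_2$.
\end{theorem}

\subsection{Hilbert targets}
For Hilbert-valued maps on $K$, let $K$ and $\fk$ act by the right regular representation.

\begin{lemma}\label{hilbert}
Let $m\in\cL_1$ and $c\in\cL_2$ be Lipschitz maps to a Hilbert space, with $\int m=0$, $\|m\|=1$ and $Q(m,c)=0$. Then $\ip m{wm}=\ip{\xi_1}{w\xi_1}$ and $\ip c{wc}=\ip{\xi_2}{w\xi_2}$ for every $w$ in the group generated by $r_1$ and $r_2$.
\end{lemma}

\begin{proof}
The bilinear form associated with $\cE$ is $K$-invariant, and $P_i$ is averaging over $K_i$. So \eqref{eigen} gives $\cE(m,c)=\cos\theta\,\cE(c)=\cos\theta\,\cE(m)$. The computation \eqref{square} can therefore be made with vectors in place of their lengths. It gives $\kappa_jm=(a_j/b_j)\kappa_jc$ for $j\in J$. Hence $\kappa m=(D_2\kappa)c$ for all $\kappa\in\fu_2$. Conjugating by $r_2$ and using \eqref{Did}, we find that $\fu_2$ annihilates
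\[
y=m+r_2m-2\cos\theta\;c .
\]
The subalgebra generated by $\fu_2$ is normalized by $\fk_2$, so it is an ideal of $\fk$. Its orthogonal complement is an ideal contained in $\fk_2$. That complement annihilates $K^0\xi_2$, which spans $\fp$, so it is zero. Thus $y$ is constant on each component of $K$.

Both $m$ and $c$ have mean zero. By (A2), one of them has the same mean on all components of $K$. By \eqref{eigen}, the other is a multiple of an average of its translates. So both have mean zero on every component, and $y=0$. In the same way $c+r_1c=2\cos\theta\,m$. Hence the linear isometry defined by $\xi_1\mapsto m$, $\xi_2\mapsto c$ commutes with $r_1$ and $r_2$.
\end{proof}

\subsection{Moving the base point}
Identify the unit sphere of $\fp$ with the visual boundary of $X$. The group $AN$ fixes $\xi_1$ and $\xi_2$. So $G$ acts smoothly on the compact manifolds
\[
\cV=K\xi_1\sqcup K\xi_2,\qquad\cB=K\cdot(\xi_1,\xi_2).
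\]
For $p\in X$, let $\mu_p$ be the unique probability measure on $\cB$ invariant under the stabilizer of $p$. By uniqueness,
\begin{equation}\label{mean}
\mu_p\text{ is the average of }\mu_{p'}\text{ over any sphere centered at }p.
\end{equation}
Here spheres carry the measure coming from the unit tangent sphere. By smoothness and homogeneity, there is $C_0$ such that $|d\mu_p/d\mu_q-1|\le C_0\,d(p,q)$ whenever $d(p,q)\le1$.

A \emph{configuration} is a Lipschitz map $F$ from $\cV$ to some cone. No equivariance is assumed. Define $F_1,F_2$ on $\cB$ by $F_i(\zeta_1,\zeta_2)=F(\zeta_i)$, and put
\[
M_p(F)=\int|F_1|^2\,d\mu_p,\qquad
Q_p(F)=\int\Bigl(\tfrac12\cos\theta\,\bigl(|F_1|^2+|F_2|^2\bigr)-\ip{F_1}{F_2}\Bigr)d\mu_p .
\]
Call $F$ \emph{$p$-balanced} if $(F_1)_*\mu_p$ is balanced. In that case $Q_p(F)\ge0$, by Corollary~\ref{gap} applied to the maps $k\mapsto F(gk\xi_i)$, where $p=go$. Call $F$ \emph{$p$-extremal} if it is $p$-balanced and $Q_p(F)=0$.

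We need two estimates for a real-valued configuration $\psi$. Subtracting the means from $\psi_1,\psi_2$ and applying Corollary~\ref{gap} gives
\begin{equation}\label{scalar}
Q_p(\psi)\ge-\frac1{2\cos\theta}\Bigl(\int\psi_1\,d\mu_p\Bigr)^2 .
\end{equation}
If $\int\psi_1\,d\mu_p\le0\le\int\psi_1\,d\mu_{p'}$, and both $p$ and $p'$ are within distance $t\le1$ of $q$, then
\begin{equation}\label{smallmean}
\Bigl(\int\psi_1\,d\mu_q\Bigr)^2\le C_0^2t^2M_q(\psi).
\end{equation}

Fix $0<\epsilon<1$. An \emph{$\epsilon$-reduction} of $F$ is a pair of configurations $(\Psi,F')$, with $\Psi$ Hilbert-valued, such that
\begin{gather}
\ip{F(\zeta)}{F(\zeta')}\le\ip{\Psi(\zeta)}{\Psi(\zeta')}+\ip{F'(\zeta)}{F'(\zeta')}\qquad(\zeta,\zeta'\in\cV),\label{red1}\\
\Bigl|\int\Psi_1\,d\mu_o\Bigr|^2\le C_0^2\epsilon^2M_o(\Psi),\label{red2}
\end{gather}
with equality in \eqref{red1} when $\zeta=\zeta'$. The supremum norms and Lipschitz constants of $\Psi$ and $F'$ are then at most those of $F$, and for every $p$
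\begin{equation}\label{additive}
M_p(F)=M_p(\Psi)+M_p(F'),\qquad Q_p(F)\ge Q_p(\Psi)+Q_p(F').
\end{equation}
An ultralimit of $\epsilon$-reductions of $F$ is an $\epsilon$-reduction of $F$. Reductions also compose without loss in $\epsilon$: if $(\Psi',F'')$ is an $\epsilon$-reduction of $F'$, then $(\Psi\oplus\Psi',F'')$ is an $\epsilon$-reduction of $F$.

\begin{lemma}\label{walk}
Let $p,q$ lie in the open ball $B(o,\epsilon/4)$. Every $p$-extremal configuration has an $\epsilon$-reduction $(\Psi,F')$ in which $F'$ is $q$-extremal.
\end{lemma}

\begin{proof}
We may assume $p\ne q$. Let $h>0$ be small, and put
\[
R_x=Q_x+\frac{C_0^2h^2}{2\cos\theta}\,M_x\qquad(x\in X).
\]

\emph{One step.} Let $x,x'\in B(o,\epsilon)$ be at distance $h$, and let $F$ be any $x$-balanced configuration. Apply Lemma~\ref{split} to $(F_1)_*\mu_{x'}$. We obtain $\psi=\ip Fe$ and an $x'$-balanced $F'$ satisfying \eqref{red1}. We have $\int\psi_1\,d\mu_{x'}\ge0$ by the choice of $e$, and $\int\psi_1\,d\mu_x\le0$ because $F$ is $x$-balanced. By \eqref{smallmean} at the point $o$, the pair $(\psi,F')$ is an $\epsilon$-reduction of $F$. By \eqref{scalar} and \eqref{smallmean} at the point $x'$, we have $R_{x'}(\psi)\ge0$. So \eqref{additive} gives
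\begin{equation}\label{step}
0\le R_{x'}(F')\le R_{x'}(F).
\end{equation}

\emph{Choice of the steps.} Fix $0<\delta<d(p,q)$. The annulus $\Omega=\{\delta<d(q,\cdot)<\epsilon/2\}$ contains $p$. For large $\Lambda$, the function $\phi=e^{-\Lambda d(q,\cdot)}$ satisfies $\Delta\phi>0$ on $\overline\Omega$. So there is $c_0>0$ such that, for small $h$ and all $x\in\Omega$, the average of $\phi$ over the sphere of radius $h$ about $x$ is at least $\phi(x)+c_0h^2$. By \eqref{mean}, for every configuration $F$ there is a point $x'$ on this sphere with
\[
R_{x'}(F)-h\phi(x')\le R_x(F)-h\phi(x)-c_0h^3 .
\]
Start at $p$ with the given configuration. As long as the current point lies in $\Omega$, move to such a point $x'$ and replace $F$ by $F'$. All points visited lie in $B(o,\epsilon)$. By \eqref{step}, the quantity $R-h\phi$ decreases by at least $c_0h^3$ at each step, and it is bounded below by $-h$. So after finitely many steps we reach a point $x_*\notin\Omega$, with an $x_*$-balanced configuration $F_*$.

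Initially $R=O(h^2)$, by extremality. Therefore
\[
0\le Q_{x_*}(F_*)\le R_{x_*}(F_*)\le O(h^2)+h\bigl(\phi(x_*)-\phi(p)\bigr).
\]
It follows that $Q_{x_*}(F_*)=O(h)$ and $\phi(x_*)\ge\phi(p)-O(h)$. For small $h$ the second inequality excludes $d(q,x_*)\ge\epsilon/2$, so $d(q,x_*)\le\delta$. Compose the reductions made along the way. Then take an ultralimit as $\delta\to0$, with $h=h(\delta)\to0$ fast enough.
\end{proof}

\begin{lemma}\label{vanish}
Let $F$ be $o$-extremal. Suppose that for every $q$ near $o$, the distance function $d(F(\cdot),F(\cdot))$ on $\cV\times\cV$ coincides with that of some $q$-extremal configuration. Then $F=0$.
\end{lemma}

\begin{proof}
We use only \eqref{eigen} and \eqref{speeds}, which are symmetric in the indices. So we may assume that $K_2\xi_1$ is connected.

If $F$ is metrically differentiable at $g\xi_i$, let $\|V\|_{i,g}$ be the speed of $t\mapsto F(ge^{tV}\xi_i)$ at $t=0$. This is a seminorm on $\fg$ whose square is quadratic. It vanishes on the Lie algebra of the stabilizer of $\xi_i$ in $G$. That algebra contains all positive root spaces, and contains $\fg_{-\alpha}$ when $\alpha(\xi_i)=0$. For $b\in AN$ we have $\|V\|_{i,kb}=\|\Ad(b)V\|_{i,k}$.

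The relation \eqref{speeds} depends only on the distance function. So for each $q$ near $o$ it holds almost everywhere on the coset $\{g:go=q\}$. This coset is diffeomorphic to $K$ by $k\mapsto kb$, where $b\in AN$ is determined by $kbo=q$. Let $q$ run over a countable dense set, and use continuity in $b$. We conclude that for almost every $k$, and all $b\in AN$ near the identity,
\begin{equation}\label{allb}
\frac{\|\Ad(b)V\|_{1,k}}{\gamma(\xi_1)}=\frac{\|\Ad(b)V\|_{2,k}}{\gamma(\xi_2)}\qquad\text{if }V\in\fg_{-\gamma},\ \gamma(\xi_1)>0,\ \gamma(\xi_2)>0 .
\end{equation}

Let $\alpha$ be a simple root with $\alpha(\xi_2)=0<\alpha(\xi_1)$. Choose a path $\alpha,\alpha_1,\dots,\alpha_l$ of distinct vertices in the Dynkin diagram with $\alpha_l(\xi_2)>0$. Then $\delta=\alpha_1+\dots+\alpha_l$ and $\gamma=\alpha+\delta$ are roots, $\ip\alpha\delta<0$, and $\delta-\alpha$ is neither a root nor zero. The root $\gamma$ is positive on both $\xi_1$ and $\xi_2$.

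Take $0\ne E\in\fg_\delta$ and any $V'\in\fg_{-\alpha}$, and put $V=[\sigma E,V']\in\fg_{-\gamma}$. Since $[E,V']=0$, we have $[E,V]=[[E,\sigma E],V']=c_1V'$ with $c_1\ne0$. Hence $\Ad(e^{tE})V=V+tc_1V'$. With $b=e^{tE}$, the right side of \eqref{allb} does not depend on $t$. So the quadratic polynomial $\|V+tc_1V'\|^2_{1,k}$ is constant, and $\|V'\|_{1,k}=0$.

Thus the Lipschitz map $m(k)=F(k\xi_1)$ is right-invariant under $\exp\fk_\alpha$ for every simple root with $\alpha(\xi_2)=0$. (This is automatic if also $\alpha(\xi_1)=0$.) These subspaces and $\fm$ generate $\fk_2$. Since $K_2\xi_1$ is connected, $K_2=K_2^0(K_1\cap K_2)$. So $P_2m=m$. By \eqref{eigen} and $\cos\theta<1$, this forces $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equality}]
The configuration $F^0(k\xi_i)=kv_i$ is $o$-balanced and has $Q_o(F^0)\le0$. So it is $o$-extremal. Fix $\epsilon$. Among all $\epsilon$-reductions $(\Psi,F)$ of $F^0$ with $F$ $o$-extremal, choose one that maximizes
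\[
\int_\cV|\Psi|^2+\iint_{\cV\times\cV}\bigl(\ip{\Psi(\zeta)}{\Psi(\zeta')}+\ip{F(\zeta)}{F(\zeta')}\bigr).
\]
The class contains $(0,F^0)$, and an ultralimit of a maximizing sequence is a maximizer.

Let $q\in B(o,\epsilon/4)$. By Lemma~\ref{walk}, $F$ has an $\epsilon$-reduction $(\Psi',F')$ with $F'$ $q$-extremal. In turn $F'$ has an $\epsilon$-reduction $(\Psi'',F'')$ with $F''$ $o$-extremal. Compare the maximizer with $(\Psi\oplus\Psi'\oplus\Psi'',F'')$. By \eqref{red1}, maximality forces $\Psi'=\Psi''=0$, and forces $F$ and $F''$ to have the same inner products. The inner products of $F'$ lie between those of $F$ and $F''$, so they are the same too. Lemma~\ref{vanish} gives $F=0$.

Now let $\epsilon\to0$ and take an ultralimit of the maps $\Psi$. We obtain a Hilbert-valued configuration $\Psi$ with
\[
|\Psi|\equiv1,\qquad\int\Psi_1\,d\mu_o=0,\qquad\ip{F^0(\zeta)}{F^0(\zeta')}\le\ip{\Psi(\zeta)}{\Psi(\zeta')}.
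\]
Then $0\le Q_o(\Psi)\le Q_o(F^0)=0$. By Lemma~\ref{hilbert},
\[
\ip{v_i}{wv_i}\le\int_K\ip{\Psi(k\xi_i)}{\Psi(kw\xi_i)}\,dk=\ip{\xi_i}{w\xi_i}.\qedhere
\]
\end{proof}

\section{Actions of the full isometry group}\label{s:triangle}

From now on $G=\Isom(X)$. In particular $K$ contains the geodesic symmetry at $o$, which acts on $\fp$ as $-1$.

\begin{theorem}\label{main}
Let $G$ act on a CAT(0) space $Z$, and suppose that the set $\cU$ of equivariant Lipschitz maps $X\to Z$ is nonempty. Put $\lambda_0=\inf_{u\in\cU}\Lip(u)$. If $u_j\in\cU$ and $\Lip(u_j)\to\lambda_0$, then the ultralimit $X\to\lim_\omega(Z,u_j(o))$ of the $u_j$ is a homothety. In particular, every $u\in\cU$ with $\Lip(u)=\lambda_0$ is a homothety.
\end{theorem}

\subsection{A right triangle in $X$}
Let $\tau$ be the highest root, and let $\beta$ be a simple root with $\ip\tau\beta>0$. The subsystem $\Phi'=\Phi\cap(\Z\tau+\Z\beta)$ has base $\{-\tau,\beta\}$. By the extended Dynkin diagrams, it has type $C_2$ with $\tau$ long if $\Phi$ has type $C_l$ or $BC_l$ ($l\ge2$), and type $A_2$ otherwise. Let $\xi$ and $\eta$ be the unit vectors along $\tau$ and $\tau+s_\beta\tau$. Both are dominant, $\eta\perp\beta$, and
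\[
\theta=\angle(\xi,\eta)\in\{\pi/4,\pi/6\}.
\]

Let $G'<G$ be the connected subgroup whose Lie algebra $\fg'$ is generated by the $\fg_\gamma$ with $\gamma\in\Phi'$. Then $X'=G'o$ is a totally geodesic irreducible symmetric space of rank two with root system $\Phi'$, and $G'$ acts on it with finite kernel. It contains the real hyperbolic space $X_\tau=\exp(\R\tau\oplus\fp_\tau)o$. Write $K_\xi,K_\eta$ for the stabilizers in $K$.

\begin{lemma}\label{lie}
The group $K_\xi$ preserves $X_\tau$, the group $K_\eta$ normalizes $G'$, and the pair $(\xi,\eta)$ is admissible.
\end{lemma}

\begin{proof}
Since $\tau$ is a longest root, $\fp_\tau$ is the top eigenspace of $(\ad\xi)^2$ on $\fp$. This gives the first claim.

Every positive root is reached from $\tau$ through a chain of roots by subtracting simple roots. A simple root $\delta\ne\beta$ orthogonal to $\eta$ is orthogonal to both $\tau$ and $\beta$. Then $\tau-j\beta-\delta$ is not a root, since its image $\tau-j\beta+\delta$ under $s_\delta$ is not. So the top eigenspace of $\ad\eta$ is $\bigoplus_j\fg_{\tau-j\beta}$. The top and bottom eigenspaces generate $\fg'$, because $\fg_{\pm\beta}=[\fg_{\pm\tau},\fg_{\pm(\beta-\tau)}]$. This gives the second claim.

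For (A1), use elements of $K$ that act on $\fa$ as $-s_\tau$ and $s_\beta$. Every component of $K$ contains an element preserving the positive chamber, and such an element fixes $\tau$. So $K\xi$ is connected. By the second claim, $K_\eta\xi$ lies in the sphere of radius $\sin\theta$ about $\cos\theta\,\eta$ in the affine space $\cos\theta\,\eta+(\R\beta\oplus\fp_\beta)$. The group $K_\eta\cap G'$ is transitive on this connected sphere. This proves (A2).
\end{proof}

Put $g_t=\exp(t\xi)$. For $s>0$ let
\[
x_1=g_so,\qquad x_2=\exp(s\eta/\cos\theta)\,o .
\]
The flat triangle $(o,x_1,x_2)$ has angles $\theta$, $\pi/2$ and $\pi/2-\theta$. Let $K'=K'_s$ be the stabilizer of $x_2$ in $G'$, and let $L=L_s$ be the stabilizer of $x_1$ in $K'$.

The directions from $x_2$ to $o$ and to $x_1$ are the two edges of the Weyl chamber of $X'$ defined by the base $\{-\tau,\beta\}$. They form an admissible pair for $(G',X')$ at $x_2$, with angle $\pi/2-\theta$. Indeed, Weyl reflections give (A1). For (A2), $K'$ is connected, and the orbit of either direction under the stabilizer of the other is a sphere of positive dimension.

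The parallel set in $X'$ of the line $x_1x_2$ is $\R\times X_\tau$. So $L$ preserves $X_\tau$ and is transitive on each sphere of $X_\tau$ centered at $x_1$.

\subsection{The triangle in the target}
Let $u$ be an equivariant Lipschitz map from $X$ to any CAT(0) space with a $G$-action. Put
\[
z_0=u(o),\qquad z_1=P_Lz_0,\qquad z_2=P_{K'}z_0,\qquad\rho_s(u)=\frac{d(z_0,z_2)}{d(o,x_2)}.
\]
The points $z_1$ and $z_2$ are the barycenters of $u$ over $Lo$ and $K'o$. So their orbit maps are locally Lipschitz on $G$. By Lemma~\ref{lie}, $K_\xi$ fixes $z_1$ and $K_\eta$ fixes $z_2$. Since $K'$ fixes $u(x_2)$, we have $\rho_s(u)\le\Lip(u)$. Corollary~\ref{angle}, applied to the admissible pair at $x_2$, gives
\begin{equation}\label{leg}
d(z_0,z_1)\ge\cos\theta\;d(z_0,z_2)=s\,\rho_s(u).
\end{equation}
Let $\Pi_su$ be the equivariant map that sends $o$ to $P_Kz_2$. By \eqref{proj},
\begin{equation}\label{descent}
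\rho_s(\Pi_su)^2\le\rho_s(u)^2-\frac{d^2(u(o),\Pi_su(o))}{d^2(o,x_2)} .
\end{equation}

\begin{lemma}\label{axis}
Suppose $\Pi_su=u$. Then $z_1$ is the midpoint of $z_0$ and $g_{2s}z_0$, and
\[
d(z_0,g_{2sj}z_0)=2s|j|\,\rho_s(u)\qquad\text{for all }j\in\Z.
\]
\end{lemma}

\begin{proof}
Let $r\in L$ be the Weyl reflection in the line $x_1x_2$. Then $ro=g_{2s}o$, so $rz_0=g_{2s}z_0$. Put $\ell=d(z_0,z_2)$. If $\ell=0$, then $K'$ fixes $z_0$ and the lemma is clear. Assume $\ell>0$.

Since $z_0=P_Kz_2$, Corollary~\ref{angle} for the pair $(\eta,\xi)$ gives $d(z_2,z_1)\ge\ell\sin\theta$. By \eqref{leg}, $d(z_0,z_1)\ge\ell\cos\theta$. Since $L$ fixes $z_2$, \eqref{proj} gives $d^2(z_0,z_1)+d^2(z_1,z_2)\le\ell^2$. So all three inequalities are equalities. By angle comparison,
\[
\angle_{z_0}(z_1,z_2)\le\theta,\qquad\angle_{z_2}(z_0,z_1)\le\pi/2-\theta .
\]

Apply Theorem~\ref{equality} to the action of $K'$ on the tangent cone at $z_2$, and to the directions of $z_0$ and $z_1$. The orbit of the first is balanced because $z_2=P_{K'}z_0$. We get $\angle_{z_2}(z_0,rz_0)\ge\pi-2\theta$. Hence
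\[
d(z_0,rz_0)\ge2\ell\cos\theta=2\,d(z_0,z_1).
\]
As $r$ fixes $z_1$, the point $z_1$ is the midpoint of $z_0$ and $g_{2s}z_0$, and $d(z_0,g_{2s}z_0)=2s\rho_s(u)$.

Next apply Theorem~\ref{equality} to the action of $K$ on the tangent cone at $z_0$, and to the directions of $z_2$ and $z_1$. The orbit of the first is balanced because $z_0=P_Kz_2$. Since $\pi$ is a multiple of $2\theta$, the two reflections generate an element $w$ with $w\xi=-\xi$. We get $\angle_{z_0}(z_1,wz_1)=\pi$, that is, $\angle_{z_0}(g_{2s}z_0,g_{-2s}z_0)=\pi$. So the translates of the segment $[z_0,g_{2s}z_0]$ by powers of $g_{2s}$ form a local geodesic, and hence a geodesic line.
\end{proof}

To find fixed points of $\Pi_s$ we need a uniform Lipschitz bound. It comes from an inequality of Doeblin--Fortet type.

\begin{lemma}\label{smooth}
There are $s_0>0$, $\vartheta<1$ and $C$, depending only on $X$, such that
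\[
\Lip(\Pi_su)\le\vartheta\Lip(u)+C\rho_s(u)\qquad(0<s\le s_0).
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a $1$-Lipschitz function on the target. Put $\phi(g)=\varphi(gz_2)$ and $h(g)=\int_K\phi(gk)\,dk$. By \eqref{W1}, it suffices to bound $|Vh|$ almost everywhere for unit vectors $V\in\fp$, viewed as left-invariant vector fields.

The point $z_2$ is a barycenter of $u$ over a set within distance $O(s)$ of $o$. On that set the Killing field of $V'\in\fp$ has length at most $(1+Cs)|V'|$. Hence
\[
|V'\phi|\le(1+Cs)\Lip(u)\,|V'|\qquad(V'\in\fp).
\]
Choose unit vectors $\kappa\in\fk_\tau$ and $e\in\fp_\tau$ with $[H,\kappa]=\tau(H)e$ for $H\in\fa$, and put $t=s|\tau|$. Then $\cosh t\,\kappa+\sinh t\,e$ lies in the Lie algebra of $K'$. Since $\phi$ is right $K'$-invariant, $e\phi=-\coth t\;\kappa\phi$.

Write $\Ad(k^{-1})V=\chi(k)e+V'(k)$ with $V'(k)\perp e$. Integration by parts on $K$ gives
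\[
Vh(g)=\int_K(V'(k)\phi)(gk)\,dk+\coth t\int_K(\kappa\chi)(k)\,\bigl(\phi(gk)-\varphi(gz_0)\bigr)\,dk .
\]
As $K$ acts irreducibly on $\fp$, we have $\int\chi^2=1/n$. So the first term is at most $(1+Cs)(1-1/n)^{1/2}\Lip(u)$ in absolute value. In the second term $|\phi(gk)-\varphi(gz_0)|\le d(z_2,z_0)$, so that term is at most $C\rho_s(u)$ in absolute value. Take $s_0$ small.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
For $0<s\le s_0$ put $\rho(s)=\inf_{u\in\cU}\rho_s(u)$. Then $\rho(s)\le\lambda_0$.

\emph{Step 1: minimizing sequences.} By \eqref{descent} and Lemma~\ref{smooth}, iterating $\Pi_s$ turns a minimizing sequence for $\rho_s$ into one whose terms are $\Lambda$-Lipschitz, with $\Lambda$ independent of $s$. Now let $u_j$ be any uniformly Lipschitz minimizing sequence for $\rho_s$. The group $G$ acts on $\lim_\omega(Z,u_j(o))$, and the ultralimit $u$ of the $u_j$ is equivariant. By \eqref{descent}, $d(u_j(o),\Pi_su_j(o))\to0$. Since barycenters pass to ultralimits,
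\[
\Pi_su=u,\qquad\rho_s(u)=\rho(s),\qquad\rho_t(u)\ge\rho(t)\quad(0<t\le s_0).
\]
In particular Lemma~\ref{axis} applies to $u$.

\emph{Step 2: $\rho(s)$ does not depend on $s$.} Take $u$ as in Step 1, with $\Lip(u)\le\Lambda$, and let $z_0,z_1$ be its points at scale $s$. The isometry $g_{s-t}$ carries the sphere $L_to$ to the sphere $L_sg_{s-t}o$. So \eqref{leg} at scale $t$ gives
\[
t\rho(t)\le d(z_0,P_{L_t}z_0)=d(g_{s-t}z_0,P_{L_s}g_{s-t}z_0)\le d(g_{s-t}z_0,z_1).
\]
Suppose $\rho(s)>0$. By Lemma~\ref{axis}, $z_0$ and $z_1$ lie on an axis of $g_{2s}$. The union of all axes splits as $\R\times Z'$, and each $g_a$ preserves this splitting and translates the factor $\R$ \cite[II.6.8]{BH}. The amount of translation is continuous and additive in $a$, so it equals $a\rho(s)$. Thus we can write
\[
z_0=(0,y),\qquad z_1=(s\rho(s),y),\qquad g_{s-t}z_0=((s-t)\rho(s),y'),
\]
where $d(y,y')\le\Lambda|s-t|$. Therefore
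\[
t^2\rho(t)^2\le t^2\rho(s)^2+\Lambda^2(s-t)^2 .
\]
This also holds if $\rho(s)=0$, since then $z_1=z_0$. Exchanging $s$ and $t$ shows that $\rho^2$ has derivative zero. So $\rho$ is a constant.

\emph{Step 3: $\rho=\lambda_0$.} Let $s_j\to0$. By Step 1 and Lemma~\ref{axis}, there are $\Lambda$-Lipschitz maps $v_j\in\cU$ with $d(v_j(o),v_j(g_{2s_j}o))\le2s_j(\rho+1/j)$. Their ultralimit $v$ satisfies $d(v(o),v(g_to))\le\rho t$ for all $t>0$. The quadratic form $|dv|^2$ is $G$-invariant, so it is a multiple of the metric of $X$. Hence $v$ is $\rho$-Lipschitz. After passing to a subsequence, there are $\epsilon_j\to0$ with
\[
d(v_j(x),v_j(x'))\le\rho\,d(x,x')+\epsilon_j\qquad\text{whenever }d(x,x')\le1 .
\]
Fix a small $r>0$. For a $1$-Lipschitz function $\varphi$ on $Z$, let $h$ be the convolution of $\varphi\circ v_j$ with the density that defines $S_r$. The Hessian of $h$ is bounded by $C_r\Lambda$. Let $p_t$ be a unit speed geodesic. The transvection from $p_0$ to $p_t$ moves points of $B(p_0,r)$ by at most $(1+Cr)t$. So $|h(p_t)-h(p_0)|\le\rho(1+Cr)t+\epsilon_j$ for small $t>0$. By Taylor's formula and \eqref{W1},
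\[
\lambda_0\le\Lip(S_rv_j)\le\rho(1+Cr)+\epsilon_j/t+C_r\Lambda t .
\]
Let $j\to\infty$, then $t\to0$, then $r\to0$. This gives $\lambda_0\le\rho$.

\emph{Step 4: conclusion.} Let $\Lip(u_j)\to\lambda_0$, and let $u$ be the ultralimit. It is $\lambda_0$-Lipschitz, and we may assume $\lambda_0>0$. By Step 3, $u_j$ is a minimizing sequence for $\rho_s$. By Step 1 and Lemma~\ref{axis}, the curve $t\mapsto u(g_to)$ is a geodesic line of speed $\lambda_0$.

Identify $\fa$ with a flat through $o$. By equivariance, $u$ maps every line of $\fa$ whose direction $\zeta$ lies in the Weyl orbit of $\xi$ to a geodesic line of speed $\lambda_0$. The images of two parallel such lines bound a flat strip. So the nonnegative function
\[
H\longmapsto\lambda_0^2|H|^2-d^2(u(0),u(H))
\]
is affine, and hence constant, on every line of direction $\zeta$. These directions span $\fa$, so the function vanishes. Every pair of points of $X$ is a $G$-translate of a pair $(0,H)$. Thus $u$ is a homothety. \qed

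\section{Lattices}

\subsection{Induction}
We use the induced space of \cite{Mo}. Give $\Gamma\backslash G$ its invariant probability measure, and normalize energy accordingly. Let $f_0\colon X\to Y$ be equivariant, locally Lipschitz and of finite energy. Let $Z$ be the space of classes of measurable, separably valued, $\Gamma$-equivariant maps $z\colon G\to Y$ at finite $L^2(\Gamma\backslash G)$-distance from $g\mapsto f_0(go)$. It is a CAT(0) space in which midpoints and barycenters are taken pointwise. For $V\in\fp$, integration along geodesics and irreducibility of $\fp$ give
\begin{equation}\label{induce}
\int_{\Gamma\backslash G}d^2\bigl(f_0(go),f_0(ge^Vo)\bigr)\,dg\le\int_{\Gamma\backslash G}|df_0(gV)|^2\,dg=\frac{E(f_0)}n\,|V|^2 .
\end{equation}
So $G$ acts on $Z$ by right translation. Equivariant maps $X\to Z$ correspond to $K$-fixed points of $Z$, and these are $\Gamma$-equivariant maps $f\colon X\to Y$. Write $u_f\colon X\to Z$ for the map corresponding to $f$.

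By \eqref{induce}, $n\Lip(u_{f_0})^2\le E(f_0)$. Conversely, if $u_f$ is Lipschitz, then the approximate energies of $f$ in the sense of \cite{KS} are at most $n\Lip(u_f)^2$. Hence
\begin{equation}\label{converse}
E(f)\le n\Lip(u_f)^2 .
\end{equation}

\begin{lemma}\label{affine}
A locally Lipschitz $\Gamma$-equivariant map $f$ from $X$ to a CAT(0) space that preserves midpoints is a homothety.
\end{lemma}

\begin{proof}
The map sends geodesics to geodesics of constant speed. So for $0\neq V\in\fp$, the function $g\mapsto d(f(go),f(ge^Vo))$ on $\Gamma\backslash G$ is invariant under the flow $e^{tV}$. By Moore's ergodicity theorem it is constant on $G^0$. Thus $|df|^2$ is a $G^0$-invariant quadratic form, and so a multiple of the metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
A harmonic map $f$ is locally Lipschitz \cite[Theorem 2.4.6]{KS}. Build $Z$ from $f_0=f$. By \eqref{induce}, \eqref{converse} and minimality of the energy, $u_f$ has the least Lipschitz constant in $\cU$. By Theorem~\ref{main}, $u_f$ is a homothety. So $u_f(o)$ is the midpoint of the points $u_f(e^{\pm V}o)$, for every $V\in\fp$. This says that $f(go)$ is the midpoint of the points $f(ge^{\pm V}o)$ for almost every $g$, and so for every $g$. Apply Lemma~\ref{affine}.
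\end{proof}

\begin{lemma}\label{finite}
Every action of $\Gamma$ on a CAT(0) space $Y$ admits a locally Lipschitz equivariant map $X\to Y$ of finite energy.
\end{lemma}

\begin{proof}
As in \cite{Sh}, we use two facts, both trivial for uniform lattices. First, the orbit map $\Gamma\to X$ is a quasi-isometric embedding \cite{LMR}. So for fixed $y\in Y$ we have $d(\gamma y,\gamma'y)\le C(1+d(\gamma o,\gamma'o))$. Second, the function $D(x)=d(x,\Gamma o)$ has exponentially small tails on $\Gamma\backslash X$ \cite[\S5]{KM}, so it is square integrable.

Choose $b$ so large that $\sum_\gamma e^{-b\,d(x,\gamma o)/2}$ is bounded on $X$. Let $w_\gamma(x)$ be the probability weights proportional to $e^{-b\,d(x,\gamma o)}$. Let $f_0(x)$ be the barycenter of the points $\gamma y$ with these weights. We have $\sum w_\gamma(x)e^{b\,d(x,\gamma o)/2}\le Ce^{bD(x)}$. By Jensen's inequality, $\sum w_\gamma(x)d(x,\gamma o)\le C+2D(x)$. Since $|\nabla w_\gamma|\le2b\,w_\gamma$, it follows from \eqref{W1} that the local Lipschitz constant of $f_0$ at $x$ is at most $C(1+D(x))$.
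\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
(1) Build $Z$ from the map of Lemma~\ref{finite}. Choose $u_j=u_{f_j}\in\cU$ with $\Lip(u_j)\to\lambda_0$. Their ultralimit $u$ is a homothety by Theorem~\ref{main}, and so $S_1u=u$. Put $\tilde f_j=S_1f_j$. The maps $u_{\tilde f_j}=S_1u_j$ also have ultralimit $u$.

For each compact $B\subset X$, the integrals $\iint_{B\times B}d(f_j(x),f_j(x'))$ are bounded by $C_B\Lip(u_j)$. By \eqref{W1}, the maps $\tilde f_j$ are therefore uniformly Lipschitz on compact sets. Put $y_j=\tilde f_j(o)$. Then $\disp(y_j)$ is bounded, and the $\tilde f_j$ have a locally Lipschitz equivariant ultralimit $f\colon X\to Y_\omega$.

Fix $V\in\fp$, and consider the distance from $\tilde f_j(go)$ to the midpoint of the points $\tilde f_j(ge^{\pm V}o)$. Since $u$ preserves midpoints, this function of $g$ tends to zero in $L^2(\Gamma\backslash G)$ along $\omega$. By equicontinuity it tends to zero pointwise. So $f$ preserves midpoints, and Lemma~\ref{affine} applies.

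(2) Now the sequence $y_j$ is bounded, so $Y$ is an invariant closed convex subset of $Y_\omega$. The function $d(f(\cdot),Y)$ on $X$ is convex and $\Gamma$-invariant. By Poincar\'e recurrence it is constant along almost every geodesic, and hence constant. By the flat quadrilateral theorem \cite[II.2.11]{BH}, the projection onto $Y$ is isometric on $f(X)$. Its composition with $f$ is the required homothety.
\end{proof}

\subsection{The corollaries}

\begin{proof}[Proof of Corollary~\ref{C}]
(1) Suppose there is no fixed point. We use a standard rescaling argument, as in \cite{Sh}. For each $j$ there is $y_j$ such that $\disp\ge\frac12\disp(y_j)$ on the ball of radius $j\disp(y_j)$ about $y_j$. Otherwise, repeatedly halving the displacement would give a Cauchy sequence converging to a fixed point. Let $Y'$ be the ultralimit of the spaces $(Y,d/\disp(y_j),y_j)$. Then $\disp\ge1/2$ on $Y'$, and on every ultralimit of $Y'$. By Theorem~\ref{B}(1), some ultralimit of $Y'$ contains a convex rescaled copy of $X$.

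By \cite[Theorem 1.3]{CL}, subsets of a CAT(0) space of dimension at most $n-1$ satisfy Jung's inequality $\operatorname{rad}\le\sqrt{(n-1)/(2n)}\,\operatorname{diam}$. For finite subsets this inequality passes to rescalings, ultralimits and closed convex subsets. It fails in $X$ for the $n+1$ vertices of a small, almost regular simplex. This is a contradiction.

(2) Let $f\colon X\to Y_\omega$ be given by Theorem~\ref{B}(1). Let $k$ be least such that every point of $f(X)$ is represented by a sequence in the $k$-skeleton. Then some $f(x)$ is represented by points $p_j$ of $k$-cells $\Delta_j$ whose distance to the $(k-1)$-skeleton is bounded below. Since there are finitely many shapes, there is $\epsilon>0$ such that $B(p_j,\epsilon)$ meets the $k$-skeleton in a Euclidean or hyperbolic ball inside the open cell $\Delta_j$ \cite[I.7]{BH}.

So $f$ maps a neighborhood of $x$ into a ball of constant curvature. As $X$ does not have constant curvature, $f$ is constant. Then for some $j$ every generator moves $p_j$ by less than $\epsilon$. So $\Gamma$ preserves $\Delta_j$ and fixes its circumcenter.
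\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
(1) The action is non-evanescent. Otherwise, by cocompactness, $\disp(\gamma_jy)$ is bounded for some $y$ and infinitely many distinct $\gamma_j$. By properness, infinitely many of the $\gamma_j$ conjugate the generators in the same way. Then $\Gamma$ has infinite center, contrary to Borel density. Now apply Theorem~\ref{B}(2). Properness excludes a fixed point, and cocompactness gives the bound on the distance.

(2) The compact group $K^0$ fixes a point, which gives a continuous equivariant map $X\to Y$. Applying $S_1$ makes it Lipschitz. The proof of Theorem~\ref{B}(1) now applies with $G^0$ in place of $\Gamma$, and ergodicity is not needed. Each element of $G^0$ moves the points $y_j$ by a bounded amount. If they were unbounded, they would accumulate at a fixed point at infinity. So they are bounded, and $Y_\omega=Y$ because $Y$ is proper.
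\end{proof}

\end{document}
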